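\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\title[Index one hypersurfaces and widths of projective spaces]{Index one minimal hypersurfaces and the first width of projective spaces}
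\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the closed two-sided minimal hypersurfaces of Morse index one in the complex and quaternionic projective spaces of every dimension and in the Cayley plane. They are exactly the minimal tubes around projective subspaces, even if a singular set of codimension seven is allowed. This completes the classification for compact symmetric spaces of rank one. The proof rests on a sum-of-squares identity for the second variation, obtained by lifting the hypersurface through the Hopf fibration. As applications, we compute the first min-max width of each of these spaces, identify its embedded minimal hypersurface of least area, and prove a sharp Willmore-type inequality in the complex and quaternionic cases.
\end{abstract}

\maketitle

\section{Introduction}

The widths $\omega_1\leq\omega_2\leq\cdots$ of a closed Riemannian manifold are min-max values of area that Gromov \cite{Gromov} proposed as a nonlinear spectrum. Each is the area, with multiplicities, of a minimal hypersurface. Their growth is described by the Weyl law of Liokumovich-Marques-Neves \cite{LMN}, and growth estimates for widths underlie the solution of Yau's conjecture by Irie-Marques-Neves \cite{IMN} and Song \cite{Song}.

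Much less is known about individual widths. The whole sequence has been found for a few surfaces, among them the round sphere (Chodosh-Mantoulidis \cite{CM}) and flat tori (Sun \cite{Sun}). In higher dimensions even $\omega_1$ is rarely known. Under positive Ricci curvature, and in the absence of one-sided hypersurfaces, it is the area of a minimal hypersurface of Morse index one (Zhou \cite{Zhou}), so one would like to list all such hypersurfaces.

The first spaces to consider are the compact symmetric spaces of rank one. In spheres, index one characterizes the equators, by Simons \cite{Simons}. In real projective spaces, do Carmo-Ritor\'e-Ros \cite{dCRR} showed that the two-sided examples are the Clifford hypersurfaces and the double cover of a hyperplane. Ram\'irez Luna \cite{Luna} went on to compute $\omega_1(\R P^n)$ in all dimensions, and also computed the index of the Clifford hypersurfaces of $\CC P^n$ and $\HH P^n$, which is one. For the projective spaces over $\CC$, $\HH$ and $\OO$, Ambrozio-Carlotto-Sharp \cite{ACS} bounded the index from below in terms of the first Betti number. To our knowledge, the classification of index one hypersurfaces in this family of spaces has remained open. We carry it out here.\medskip

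Throughout, $P=\K P^n$, where either $\K\in\{\CC,\HH\}$ and $n\geq2$, or $\K=\OO$ and $n=2$. The metric has sectional curvatures in $[1,4]$, and we write
\[
d=\dim_\R\K,\qquad r=d-1,\qquad k=dn-1,\qquad m=k+r=d(n+1)-2 .
\]
Hypersurfaces of $P$ have dimension $k$, and $P$ is Einstein with constant $k+3r$. For $0\leq j\leq n-1$, put $\ell=d(j+1)-1$. The tube of radius $\rho\in(0,\frac\pi2)$ around $\K P^j$ has area
\begin{equation}\label{eq:tube}
\frac{|S^\ell|\,|S^{m-\ell}|}{|S^r|}\cos^\ell\rho\,\sin^{m-\ell}\rho ,
\end{equation}
and it is minimal exactly when $\cos^2\rho=\ell/m$. We call this minimal tube the \emph{Clifford hypersurface} $C_j$. It is congruent to $C_{n-1-j}$, and $C_0$ is a geodesic sphere.

Our first main result is the classification. It includes singular hypersurfaces (see Section \ref{sub:widths} for the definitions), which min-max theory may produce when $\dim P\geq8$.

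\begin{thmA}
Let $\Sigma$ be a closed minimal hypersurface of $P$ which is either smooth, immersed and two-sided, or embedded with optimal regularity. Then $\Sigma$ has Morse index one if and only if it is congruent to one of $C_0,\ldots,C_{n-1}$.
\end{thmA}

Our second main result is the value of the first width.

\begin{thmB}
Let $j=\lfloor\frac{n-1}2\rfloor$ and $\ell=d(j+1)-1$. Then
\[
\omega_1(P)=|C_j|=\frac{|S^\ell|\,|S^{m-\ell}|}{|S^{r}|}\Big(\frac \ell m\Big)^{\ell/2}\Big(\frac{m-\ell}m\Big)^{(m-\ell)/2}.
\]
If $n$ is odd, then also $\omega_1(P)=\cdots=\omega_{d+1}(P)$.
\end{thmB}

For instance,
\[
\omega_1(\CC P^2)=\frac{3\sqrt3}{8}\pi^2,\qquad
\omega_1(\HH P^2)=\frac{343\sqrt{21}}{10^5}\pi^4,\qquad
\omega_1(\OO P^2)=\frac{2\pi^8}{7!}\cdot\frac{7^{7/2}\,15^{15/2}}{22^{11}} .
\]

Our starting point is the work of Chen-Gaspar \cite{CG}. They lift cycles and functions through a Riemannian submersion, and bound the widths of the total space by those of the base times the largest fiber volume. We use the lifting in the opposite direction, since here it is the total space that is well understood. Applied to $\R P^{m+1}\to\K P^n$, their inequality and the result of \cite{Luna} give a lower bound for $\omega_1(\K P^n)$. This bound is sharp for odd $n$, so the value of $\omega_1$ in that case already follows from those two papers. It is not sharp for even $n$, because the smallest Clifford hypersurface of the sphere is then not a union of Hopf fibers.

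We therefore lift the second variation instead of the sweepouts. The lift $\tS\subset S^{m+1}\subset\K^{n+1}$ of $\Sigma$ is minimal, but the hypothesis controls only the variations that are constant on fibers, so \cite{dCRR} does not apply to it. If $x$ is its position vector and $N$ its unit normal, the entries of $xx^*$, $NN^*$ and $xN^*$ are such variations. These test functions, and the use of the third to balance the other two, are modelled on \cite{dCRR}. The new ingredient is the identity
\[
Q(xx^*-xN^*M)+Q(NN^*-xN^*M')=-2r\int_{\tS}|x-M^*N|^2-2\sum_{a=1}^r\int_{\tS}|\zeta_a-M'^*N|^2
\]
for the index form $Q$. It holds for all constant matrices $M,M'$, with explicit vectors $\zeta_a$ built from the shape operator. The Cayley plane has no Hopf fibration, but the identity survives there as an inequality in the exceptional Jordan algebra. The argument needs zero mean curvature, and it does not solve the isoperimetric problem in $P$.\medskip

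We give two applications. The first is a projective version of the Solomon-Yau problem on the least area of a non-equatorial minimal hypersurface of the sphere.

\begin{corC}
Every smooth closed embedded minimal hypersurface of $P$ has area at least $|C_{\lfloor(n-1)/2\rfloor}|$, with equality only if it is congruent to $C_{\lfloor(n-1)/2\rfloor}$.
\end{corC}

A solution of the spherical problem has been announced in \cite{SY}. We do not use it. After lifting, it would give the inequality in Corollary C for odd $n$, but not for even $n$. The second application is the analogue of inequalities of Ros \cite{Ros} and Viana \cite{Viana} in real projective spaces.

\begin{corD}
Let $\K\in\{\CC,\HH\}$, and let $\Sigma\subset\K P^n$ be a smooth closed connected embedded hypersurface, with sum of principal curvatures $H$. Then
\[
\int_\Sigma\Big(1+\frac{H^2}{m^2}\Big)^{m/2}\geq|C_{\lfloor(n-1)/2\rfloor}|,
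\]
with equality only if $\Sigma$ is congruent to $C_{\lfloor(n-1)/2\rfloor}$.
\end{corD}

\subsection*{Organization}
Section 2 collects what we need about widths, about test functions on singular hypersurfaces, and about the Hopf lift.

Section 3 proves the identity above, and Theorem A over $\CC$ and $\HH$.

Section 4 proves Theorem A for the Cayley plane.

Section 5 derives Theorem B and the two corollaries.

\section{Preliminaries}

\subsection{Widths and minimal hypersurfaces}\label{sub:widths}

A \emph{$p$-sweepout} of $P$ is a map $\Phi$ from a finite complex to the space of mod $2$ $k$-cycles which is continuous in the flat topology, has no concentration of mass, and satisfies $\Phi^*\bar\lambda^p\neq0$. Here $\bar\lambda$ generates the first mod $2$ cohomology of the cycle space. The width $\omega_p(P)$ is the infimum of $\sup\mathbf M\circ\Phi$ over all $p$-sweepouts; see \cite{LMN}. The class $\bar\lambda$ is nonzero on a loop $t\mapsto\partial\Omega_t$ precisely when the $L^1$-continuous path $\Omega_t$ joins a set to its complement.

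A \emph{closed embedded minimal hypersurface with optimal regularity} is the support of a nonzero stationary integral $k$-varifold whose singular set has Hausdorff dimension at most $k-7$. In this case $\Sigma$ denotes the regular part and $\sing\Sigma$ the singular set. Since $P\setminus\sing\Sigma$ is simply connected, $\Sigma$ is two-sided.

In both settings of Theorem A we fix a unit normal $\nu$ and set
\[
A_\Sigma X=\nabla_X\nu,\qquad q=|A_\Sigma|^2+k+3r,\qquad L=\Delta+q,\qquad Q(f)=\int_\Sigma|\nabla f|^2-q|f|^2 .
\]
The \emph{index} of $\Sigma$ is the index of $Q$ on compactly supported Lipschitz functions. If $f$ takes values in a Euclidean space, $Q(f)$ is the sum of the values of $Q$ on its coordinates.

We use the following existence result; see also \cite[Theorem 2]{CG}.

\begin{thm}[\cite{Zhou}, {\cite[Theorem 1.3]{Li}}]\label{thm:minmax}
There is a stationary integral varifold of mass $\omega_1(P)$ whose support is a closed embedded minimal hypersurface with optimal regularity and index at most one.
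\end{thm}

The next lemma goes back to Marques-Neves \cite{MN} and Zhou \cite{Zhou}. We include its short proof.

\begin{lem}\label{lem:sweep}
If $\Sigma\subset P$ is a smooth closed connected embedded minimal hypersurface, then $\omega_1(P)\leq|\Sigma|$. The inequality is strict if $\Sigma$ has index at least two.
\end{lem}

\begin{proof}
The hypersurface separates $P$. Let $\Omega_t$ be the set where the signed distance to $\Sigma$ is less than $t$. The cycle $\partial\Omega_t$ lies in the image of the smooth map $y\mapsto\exp_y(t\nu)$, so by the area formula and compactness this family has no concentration of mass. Hence it is a $1$-sweepout. Up to the cut locus, the Jacobian $J$ of that map satisfies $\partial_t^2\log J\leq-(k+3r)$, and $\partial_t\log J=0$ at $t=0$. Therefore $|\partial\Omega_t|\leq e^{-(k+3r)t^2/2}|\Sigma|$, which proves the first claim.

If the index is at least two, there is a smooth $f$ with $Q(f)<0$ and $\int qf=0$. Let $\Psi_s$ be the flow of a vector field extending $f\nu$. The function $(t,s)\mapsto|\Psi_s(\partial\Omega_t)|$ is smooth near the origin and critical there, with negative definite Hessian $t^2Q(1)+s^2Q(f)$. Using the preceding bound for $t$ away from $0$, we get $\sup_t|\Psi_s(\partial\Omega_t)|<|\Sigma|$ for small $s\neq0$.
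\end{proof}

\begin{rmk}\label{rmk:tube}
Suppose that $\Sigma$, as in Theorem A, is connected and lies in a tube around $\K P^j$. Then the tube is minimal, so it is $C_j$, and $\Sigma$ is all of it. In the immersed case this holds because $\Sigma$ covers $C_j$, which is simply connected: we may take $j\leq n-2$, and then $C_j$ is a bundle over $\K P^j$ whose fiber is a sphere of dimension at least three. In the embedded case it holds because $\Sigma$ is open and closed in the connected set $C_j\setminus\sing\Sigma$.
\end{rmk}

\subsection{Test functions} In this subsection $\Sigma$ is as in Theorem A and has index at most one. We call a smooth function $f$ on $\Sigma$, possibly vector valued, \emph{admissible} if it is bounded and $|\nabla f|^2\leq Cq$ for some constant $C$.

\begin{lem}\label{lem:cutoff}
The function $q$ is integrable. There are compactly supported Lipschitz functions $0\leq\eta_i\leq1$ with $\eta_i\to1$ pointwise and $\int q|\nabla\eta_i|^2\to0$. Moreover:
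\begin{enumerate}
\item[(i)] If $Z$ is a smooth tangent field with $|Z|+|\dv Z|\leq Cq$, then $\int_\Sigma\dv Z=0$.
\item[(ii)] $\Sigma$ is connected and has index exactly one.
\item[(iii)] If $f$ is admissible and $\int_\Sigma qf=0$, then $Q(f)\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\sing\Sigma=\emptyset$, take $\eta_i=1$. Otherwise $k\geq7$, and we use a standard covering argument. Monotonicity gives $|\Sigma\cap B_\rho|\leq C\rho^k$. Given $\delta\in(0,1)$, cover $\sing\Sigma$ by finitely many balls $B_{\rho_l}(p_l)$ centered on it, with $\sum\rho_l^{k-4}<\delta$. Let $\eta$ be the minimum of the linear cutoffs that vanish on $B_{\rho_l}(p_l)$ and equal $1$ off $B_{2\rho_l}(p_l)$. Then
\[
|\nabla\eta|^2\leq\sum_l\rho_l^{-2}\,\mathbf 1_{B_{2\rho_l}(p_l)},\qquad\int|\nabla\eta|^2\leq C\delta .
\]
Since the index is finite, $Q\geq0$ on functions supported outside some compact subset of $\Sigma$. Let $p\in\sing\Sigma$, let $\rho$ be less than a fixed small radius, and apply this to the product of $\eta$ with a cutoff between $B_{2\rho}(p)$ and $B_{4\rho}(p)$. As $\delta\to0$, Fatou's lemma gives $\int_{B_{2\rho}(p)}q\leq C\rho^{k-2}$. Hence $q$ is integrable and $\int q|\nabla\eta|^2\leq C\delta$ for small $\delta$. This produces the $\eta_i$.

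Statement (i) follows from $|\int\eta_i\dv Z|\leq C(\int q)^{1/2}(\int q|\nabla\eta_i|^2)^{1/2}$. For admissible $f$ we have $Q(\eta_if)\to Q(f)$, so $Q$ cannot be negative definite on a plane of real admissible functions. As $Q$ is negative definite on locally constant functions, (ii) follows. Finally, $\int qf=0$ says that the coordinates of $f$ are $Q$-orthogonal to $1$, and $Q(1)<0$. This gives (iii).
\end{proof}

We will have to exclude one degenerate situation, modelled on cones with vertex at a point of $P$. The next lemma does this.

\begin{lem}\label{lem:cone}
There are no smooth functions $h\colon\Sigma\to[0,1]$ and $\phi\colon\Sigma\to(0,\infty)$ such that
\begin{gather}
\Delta h=2d-2(m+1)h,\qquad|\nabla h|^2=4h(1-h),\label{eq:h}\\
\phi^2\leq q,\qquad L\phi\geq2m\phi,\qquad\ip{\nabla h}{\nabla\phi}=2h\phi.\label{eq:phi}
\end{gather}
\end{lem}

\begin{proof}
Suppose they exist, and let $f=h-\frac d{m-1}$. Since $0<\frac d{m-1}<1$, the second equation in \eqref{eq:h} shows that $f\not\equiv0$. We have $\dv(\phi^2\nabla f)=-2(m-1)\phi^2f$. By Lemma \ref{lem:cutoff}(i),
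\[
\int\phi^2f=0,\qquad\int\phi^2|\nabla f|^2=2(m-1)\int\phi^2f^2 .
\]
For compactly supported Lipschitz $\psi$,
\[
Q(\phi\psi)=\int\phi^2|\nabla\psi|^2-\psi^2\phi L\phi\leq\int\phi^2\big(|\nabla\psi|^2-2m\psi^2\big).
\]
Take $\psi=\eta_i(a+bf)$ with $(a,b)\in\R^2$. As $i\to\infty$, the right side converges to the negative definite form $-2ma^2\int\phi^2-2b^2\int\phi^2f^2$. So the index is at least two, a contradiction.
\end{proof}

\subsection{The Hopf lift}\label{sub:lift} Let $\K\in\{\CC,\HH\}$, with standard basis $i_0=1,i_1,\ldots,i_r$. Elements of $\K^{n+1}$ are columns, scalars act on the right, and $*$ is the conjugate transpose. Vectors and matrices carry the real inner product $\ip FG=\re\tr(F^*G)$. Recall that $\re\tr(FG)=\re\tr(GF)$.

The Hopf map $\pi\colon S^{m+1}\to\K P^n$ is a Riemannian submersion whose fibers are great $r$-spheres. For a two-sided hypersurface $\Sigma$, let $\tS$ be the pullback of this bundle to $\Sigma$. It is an $m$-dimensional hypersurface of $S^{m+1}$, with position vector $x$. Its unit normal $N$ is the horizontal lift of $\nu$, and we write $AX=\partial_XN$. Horizontality means $x^*N=0$. Hence, for $1\leq a\leq r$, the vectors $xi_a$ and $Ni_a$ are tangent to $\tS$; the first are vertical and the second horizontal. Differentiating $N(x\lambda)=N(x)\lambda$, $|\lambda|=1$, we find
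\begin{equation}\label{eq:vertical}
A(xi_a)=Ni_a,\qquad1\leq a\leq r.
\end{equation}
The horizontal block of $A$ is $A_\Sigma$. It follows that
\[
\tr A=\tr A_\Sigma,\qquad|A|^2=|A_\Sigma|^2+2r,\qquad q=|A|^2+m .
\]

We identify functions on $\Sigma$ with functions on $\tS$ that are constant on fibers. As in \cite[Section 4]{CG}, lifting preserves the length of the gradient and multiplies integrals by $|S^r|$. It commutes with $\Delta$ because the fibers are totally geodesic. So the index form of $\tS$ restricts on these functions to $|S^r|$ times that of $\Sigma$. If $\Sigma$ has index one, lifting the $\eta_i$ shows that Lemma \ref{lem:cutoff}(i) holds on $\tS$, for fields that need not be invariant.

\section{Index one hypersurfaces of $\CC P^n$ and $\HH P^n$}

Let $\K\in\{\CC,\HH\}$, and let $\Sigma$ be as in Theorem A, of index one. In this section all integrals, and the form $Q$, are taken on $\tS$. Consider
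\[
u=xx^*,\qquad v=NN^*,\qquad w=xN^*,\qquad\zeta_a=A(Ni_a)\,\bar i_a\quad(1\leq a\leq r).
\]
The matrix-valued functions $u,v,w$ are constant on fibers and admissible.

\begin{lem}\label{lem:herm}
For each $a$, we have $\int N\zeta_a^*=\int\zeta_aN^*$.
\end{lem}

\begin{proof}
Let $\{e_l\}$ be an orthonormal tangent frame. The tangent field $Ni_a$ has divergence $\sum_l\ip{(Ae_l)i_a}{e_l}$. This vanishes because $A$ is symmetric and multiplication by $i_a$ is skew. The derivative of the matrix $Ni_aN^*$ along this field is
\[
A(Ni_a)\,i_aN^*+Ni_a\,\big(A(Ni_a)\big)^*=-\zeta_aN^*+N\zeta_a^* .
\]
It is therefore a divergence, and it integrates to zero by Lemma \ref{lem:cutoff}(i).
\end{proof}

\begin{prop}\label{prop:identity}
For all constant $(n+1)\times(n+1)$ matrices $M,M'$ over $\K$,
\begin{gather}
Q(wM)=-2r\int|M^*N|^2,\label{eq:wM}\\
Q(u-wM)+Q(v-wM')=-2r\int|x-M^*N|^2-2\sum_{a=1}^r\int|\zeta_a-M'^*N|^2.\label{eq:main}
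\end{gather}
\end{prop}

\begin{proof}
Since $\tS$ is minimal, $\Delta x=-mx$ and $\Delta N=-|A|^2N$. Hence
\[
Lw=2\mathcal A,\qquad\text{where}\quad\mathcal A=\sum_le_l(Ae_l)^*=\sum_l(Ae_l)e_l^*=\mathcal A^* .
\]
For $y\in\{x,N\}$ we have $e_l^*y=\sum_{a=1}^r\ip{e_l}{yi_a}\,\bar i_a$, so $\mathcal Ay=\sum_{a=1}^rA(yi_a)\,\bar i_a$. With \eqref{eq:vertical}, this gives
\[
\mathcal Ax=rN,\qquad\mathcal AN=\sum_a\zeta_a .
\]
Consequently
\begin{align*}
\ip{wM}{L(wM)}&=2\re\tr(M^*Nx^*\mathcal AM)=2r|M^*N|^2,\\
\ip{u}{L(wM)}&=2\re\tr(xx^*\mathcal AM)=2r\ip x{M^*N},\\
\int\ip{v}{L(wM')}&=2\sum_a\int\re\tr(N\zeta_a^*M')=2\sum_a\int\ip{\zeta_a}{M'^*N}.
\end{align*}
The last step uses Lemma \ref{lem:herm}. Lemma \ref{lem:cutoff}(i) allows us to integrate by parts, and we obtain \eqref{eq:wM} together with
\begin{align}
Q(u-wM)&=Q(u)+2r\int\big(1-|x-M^*N|^2\big),\label{eq:u}\\
Q(v-wM')&=Q(v)+2\sum_a\int\big(|\zeta_a|^2-|\zeta_a-M'^*N|^2\big).\label{eq:v}
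\end{align}

If $|y|=1$ and $\ip Yy=0$, then $|Yy^*+yY^*|^2=2|Y|^2-2\sum_{a=1}^r\ip Y{yi_a}^2$. Applying this with $(y,Y)=(x,e_l)$ and $(y,Y)=(N,Ae_l)$, we find
\[
|\nabla u|^2=2m-2r,\qquad|\nabla v|^2=2|A|^2-2\sum_a|\zeta_a|^2 .
\]
Since $|u|=|v|=1$ and $q=|A|^2+m$, it follows that
\[
Q(u)+Q(v)=-\int\Big(2r+2\sum_a|\zeta_a|^2\Big).
\]
Adding \eqref{eq:u} and \eqref{eq:v} now gives \eqref{eq:main}.
\end{proof}

To apply Lemma \ref{lem:cutoff}(iii), we must choose $M$ and $M'$ so that both test functions have weighted mean zero.

\begin{lem}\label{lem:invertible}
The matrix $b=\int qw$ is invertible.
\end{lem}

\begin{proof}
Suppose that $bc=0$ for a unit vector $c$, and let $M=cc^*$. Then $\int q\,wM=0$, so $Q(wM)\geq0$. By \eqref{eq:wM}, $c^*N\equiv0$. We show that $h=|c^*x|^2$ and $\phi=|A|$ contradict Lemma \ref{lem:cone}. Both are constant on fibers, and $\phi$ is smooth and positive because $|A|^2\geq2r$.

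For $0\leq a\leq r$ let $y_a=\ip{ci_a}x$, so that $h=\sum_ay_a^2$. From $\ip{ci_a}N\equiv0$ we get
\[
\nabla y_a=ci_a-y_ax,\qquad\nabla_X\nabla y_a=-y_aX,\qquad A\nabla y_a=0 .
\]
The first two formulas give \eqref{eq:h}. Differentiating the third and using the Codazzi equation gives $\nabla_{\nabla y_a}A=y_aA$, and therefore $\ip{\nabla h}{\nabla\phi}=2h\phi$. Clearly $\phi^2\leq q$. Finally, Simons' identity $\Delta A=(m-|A|^2)A$ (see \cite{Simons}) and Kato's inequality give $L\phi\geq2m\phi$.
\end{proof}

\begin{proof}[Proof of Theorem A for $\K\in\{\CC,\HH\}$]
Let $\Sigma$ have index one, and take $M=b^{-1}\int qu$ and $M'=b^{-1}\int qv$. By Lemma \ref{lem:cutoff}(iii), both terms on the left of \eqref{eq:main} are nonnegative. Hence $x=M^*N$ on $\tS$.

The real span of $\tS$ is a $\K$-subspace of real codimension at most one, so it is $\K^{n+1}$. Thus $M^*$ is invertible, and $N=Tx$ for a constant invertible matrix $T$. Differentiating, we get $TX=AX$ for all tangent vectors $X$.

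It follows that the constant $2$-form $\beta(X,Y)=\ip{TX}Y-\ip X{TY}$ vanishes on $N^\perp=\R x\oplus T_x\tS$. Equivalently, $N^\flat\wedge\beta=0$. The normals $N=Tx$ span $\R^{m+2}$, so $\beta=0$ and $T$ is symmetric.

Since $T$ preserves $T_x\tS$, it also preserves the plane spanned by $x$ and $N$. There $Tx=N$ and $\ip{TN}x=1$, so its eigenvalues on this plane are $\kappa$ and $-1/\kappa$ for some $\kappa>0$. The function $\kappa$ is continuous and takes values in the spectrum of $T$, so it is constant on the connected manifold $\tS$. Because $\tS$ spans, we conclude that $\K^{n+1}=W_+\oplus W_-$, where $W_\pm$ are the corresponding eigenspaces. They are orthogonal nonzero $\K$-subspaces. The equation $\ip{Tx}x=0$ reads $|x_-|=\kappa|x_+|$. So $\Sigma$ lies in a tube around the projective subspace defined by $W_+$, and Remark \ref{rmk:tube} applies.

Conversely, the lift of $C_j$ is $S^\ell(\sqrt{\ell/m})\times S^{m-\ell}(\sqrt{1-\ell/m})$, on which $q=2m$. The eigenfunctions of $-\Delta$ with eigenvalue less than $2m$ are the constants and the linear functions. Only the constants descend to $C_j$, so the index is one, as found in \cite{Luna}.
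\end{proof}

\section{Index one hypersurfaces of the Cayley plane}

The map $[x]\mapsto xx^*$ embeds $\K P^n$ in the Hermitian matrices. It sends the unit normal to $\nu=xN^*+Nx^*$, and $v=\nu^2-u$. In this form the test functions of Section 3 make sense over $\OO$, with $\nu/2$ in place of $w$.

\subsection{The exceptional Jordan algebra} The facts recalled before Lemma \ref{lem:oct} are classical; see \cite{Baez,Harvey,Yokota}. Give the $3\times3$ octonionic matrices the inner product $\ip ab=\sum_{j,l}\re(\bar a_{jl}b_{jl})$. Let $\J$ be the space of Hermitian ones, with product $a\circ b=\frac12(ab+ba)$. Then $\ip{a\circ b}c=\ip a{b\circ c}$. The automorphism group $F_4$ acts isometrically, so derivations are skew.

Let $E_1,E_2,E_3$ be the diagonal idempotents. Let $F_{jl}(\beta)=F_{lj}(\bar\beta)$ have entry $\beta$ in position $(j,l)$, entry $\bar\beta$ in position $(l,j)$, and zeros elsewhere. For distinct $j,l,p$,
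\begin{equation}\label{eq:rules}
\begin{gathered}
F_{jl}(\beta)\circ F_{jl}(\beta')=\ip\beta{\beta'}(E_j+E_l),\qquad2F_{jl}(\beta)\circ F_{lp}(\beta')=F_{jp}(\beta\beta'),\\
2E_j\circ F_{jl}(\beta)=F_{jl}(\beta),\qquad E_p\circ F_{jl}(\beta)=0 .
\end{gathered}
\end{equation}

The Cayley plane is $P=\{u\in\J:u^2=u,\ \tr u=1\}$, with the metric $g=\frac12\ip\cdot\cdot$. Its points satisfy $|u_{jl}|^2=u_{jj}u_{ll}$ and $u_{33}u_{12}=u_{13}u_{32}$. We have $T_uP=\{X:2u\circ X=X\}$, and the second fundamental form of $P$ in $\J$ is
\begin{equation}\label{eq:II}
\mathrm{II}(X,Y)=2X\circ Y-4g(X,Y)u .
\end{equation}
The group $F_4$ is transitive on the unit tangent bundle of $P$.

\emph{Given $a,b\in\J$, some element of $F_4$ makes $b$ diagonal and all entries of $a$ complex.} Indeed, first diagonalize $b$. The subgroup $\mathrm{Spin}(8)$ fixing the $E_j$ is transitive on the product of the unit spheres of $F_{12}(\OO)$ and $F_{13}(\OO)$, so we can make $a_{12}$ and $a_{13}$ real. An automorphism of $\OO$ then moves $a_{23}$ into $\CC$.

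Let $M$ be a \emph{complex} $3\times3$ matrix with \emph{real trace}. Write $M=R+K$, with $R$ Hermitian and $K\in\mathfrak{su}(3)$. Then $Da=aK-Ka$ is a derivation of $\J$, and the Hermitian part of $aM$ is
\[
\Theta a=a\circ R+\tfrac12Da,\qquad a\in\J .
\]
Two complex numbers associate with any octonion. Hence the octonionic matrices form a bimodule over the complex ones, conjugation by $SU(3)$ acts on $\J$ by automorphisms, and
\begin{equation}\label{eq:MM}
\ip{aM}{bM}=\ip{a\circ b}{MM^*},\qquad a,b\in\J .
\end{equation}
For $v\in P$ we have $\Theta v\in\R v\oplus T_vP$. On this space we use the norm
\[
\|cv+Y\|^2=c^2+2|Y|^2,\qquad c\in\R,\ Y\in T_vP .
\]
The next lemma makes up for the lack of associativity.

\begin{lem}\label{lem:oct}
For $v\in P$ and $M$ as above, $|vM|^2\geq\|\Theta v\|^2$.
\end{lem}

\begin{proof}
Let $c=\ip vR=\ip v{\Theta v}$. Decomposing $R$ into eigenvectors of multiplication by $v$ gives $2|v\circ R|^2=\ip v{R^2}+c^2$. Also $2v\circ Dv=Dv$. Thus
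\[
\|\Theta v\|^2=2|\Theta v|^2-c^2=\ip v{R^2}+\ip{Dv}R+\tfrac12|vK-Kv|^2 .
\]
Since $MM^*=R^2-DR+KK^*$, formula \eqref{eq:MM} gives $|vM|^2=\ip v{R^2}+\ip{Dv}R+|vK|^2$. As $|Kv|=|vK|$, we obtain
\[
|vM|^2-\|\Theta v\|^2=\ip{vK}{Kv}.
\]

We show that this is nonnegative. Since $\tr K=0$, after conjugating by $SU(3)$ and possibly replacing $K$ by $-K$ we may assume that $K=i\operatorname{diag}(\kappa_1,\kappa_2,\kappa_3)$ with $\kappa_1,\kappa_2\geq0\geq\kappa_3$. By density we may assume that no entry of $v$ vanishes. Let $\theta_{jl}\in[0,\frac\pi2]$ be the angle between $v_{jl}$ and $\CC$, and put $y_j=\kappa_jv_{jj}$. Because $i$ commutes with $\CC$ and anticommutes with $\CC^\perp$,
\[
\ip{vK}{Kv}=\sum_{j,l}\kappa_j\kappa_l\ip{v_{jl}i}{iv_{jl}}=\sum_{j,l}y_jy_l\cos2\theta_{jl}.
\]
Left and right multiplications by unit octonions are isometries, and $\CC$ is a subalgebra. So the relation $v_{33}v_{12}=v_{13}v_{32}$ implies $\theta_{12}\leq\theta_{13}+\theta_{23}$. Choose $\theta_1\in[0,\theta_{13}]$ and $\theta_2\in[0,\theta_{23}]$ with $\theta_1+\theta_2=\theta_{12}$. Since $y_1y_3\leq0$ and $y_2y_3\leq0$, the last sum is at least
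\[
\big|y_1e^{2i\theta_1}+y_2e^{-2i\theta_2}+y_3\big|^2\geq0.\qedhere
\]
\end{proof}

\subsection{The second variation} Let $\Sigma$ be as in Theorem A, of index one in $P=\OO P^2$. We write $A=A_\Sigma$, so that $q=|A|^2+36$, and we note that $m=22$. Regard the position $u$ and the unit normal $\nu$ as $\J$-valued functions, and put
\[
v=\nu^2-u,\qquad z=I-u-v,\qquad\mathcal B=\sum_le_l\circ Ae_l ,
\]
where $\{e_l\}$ is a $g$-orthonormal tangent frame.

To check an $F_4$-equivariant identity at a point, we may assume there that $u=E_1$ and $\nu=F_{12}(1)$. We call this an \emph{adapted frame}. In it $v=E_2$ and $z=E_3$, so $v$ and $z$ take values in $P$. The tangent space of $\Sigma$ is the sum of $\mathcal V=F_{12}(\operatorname{Im}\OO)$ and $F_{13}(\OO)$. Let $\xi_a=F_{12}(i_a)$, $1\leq a\leq7$, be the standard basis of $\mathcal V$, and let $U_a=F_{13}(\beta_a)$ be the component of $A\xi_a$ in $F_{13}(\OO)$. Set
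\[
\alpha=\sum_ag(A\xi_a,\xi_a),\qquad\sigma=\sum_ag(A\xi_a,A\xi_a),\qquad\gamma=2\sum_a\xi_a\circ U_a=-F_{23}\Big(\sum_ai_a\beta_a\Big).
\]
From $\tr A=0$, the rules \eqref{eq:rules} and the Cauchy-Schwarz inequality, we get
\begin{equation}\label{eq:B}
\mathcal B=\alpha(v-z)+\gamma,\qquad\alpha^2+\tfrac12|\gamma|^2\leq7\sigma .
\end{equation}

By \eqref{eq:rules} and \eqref{eq:II}, for $X$ tangent to $\Sigma$ with component $X_{\mathcal V}=2v\circ X$ in $\mathcal V$,
\begin{equation}\label{eq:first}
\partial_X\nu=AX+2\nu\circ X,\qquad\partial_Xv=2\nu\circ AX-X_{\mathcal V},
\end{equation}
and
\begin{equation}\label{eq:lapu}
\sum_le_l^2=15u+7v+8z,\qquad\Delta u=-30u+14v+16z .
\end{equation}
In particular $u,v,\nu$ are admissible, $|\nabla u|^2=30$, and $|\nabla v|^2=2(|A|^2-\sigma)+14$. Hence
\begin{equation}\label{eq:uv}
Q(u)+Q(v)=-\int(28+2\sigma).
\end{equation}

Since $P$ is Einstein and $\tr A=0$, the Codazzi equation gives $\dv A=0$. Take the frame $\{e_l\}$ geodesic at the point under consideration. Then $\sum\partial_{e_l}(Ae_l)=-|A|^2\nu+2\mathcal B$, and
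\[
\sum_l\partial_{e_l}(2\nu\circ e_l)=2\mathcal B+4\sum_l(\nu\circ e_l)\circ e_l+2\nu\circ\Delta u=2\mathcal B+8\nu-16\nu .
\]
Therefore
\begin{equation}\label{eq:Lnu}
L\nu=4\mathcal B+28\nu .
\end{equation}

The following identities take the place of Lemma \ref{lem:herm}.

\begin{lem}\label{lem:int}
We have $\int\nu\circ L\nu=56\int v$. For every derivation $D$ of $\J$,
\[
\int\ip{Du}\nu=\int\ip{Dv}\nu=\int\ip{Du}{L\nu}=\int\ip{Dv}{L\nu}=0 .
\]
\end{lem}

\begin{proof}
We compute three divergences and apply Lemma \ref{lem:cutoff}(i) to each.

First, \eqref{eq:rules} and the symmetry of $A$ give
\[
4\sum_l(\nu\circ Ae_l)\circ e_l=-\alpha\nu+F_{13}\Big(\sum_ai_a\beta_a\Big)=-2\nu\circ\mathcal B .
\]
By \eqref{eq:first} and \eqref{eq:lapu}, the $\J$-valued form $X\mapsto2v\circ X$ therefore has divergence
\begin{equation}\label{eq:div}
-2\nu\circ\mathcal B-14(u+v)+28v=14(v-u)-2\nu\circ\mathcal B .
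\end{equation}
So $\int\nu\circ\mathcal B=7\int(v-u)$. The first claim follows from \eqref{eq:Lnu} and $\nu^2=u+v$.

Next, $Du$, $Dv$, $Dz$ are tangent to $P$ at $u$, $v$, $z$, and they sum to zero. Hence
\[
\ip{Dz}\nu=0,\qquad\ip{Du}\nu=-\ip{Dv}\nu,\qquad\ip{Du}{\mathcal B}=0,\qquad\ip{Dv}{\mathcal B}=\ip{Dv}\gamma .
\]
Since $\sum\ip{De_l}{Ae_l}=0$, the form $X\mapsto\ip{DX}\nu$ has divergence
\[
\Big\langle D\Big(\Delta u+\sum_le_l^2\Big),\nu\Big\rangle=36\ip{Dv}\nu .
\]
Thus $\int\ip{Dv}\nu=\int\ip{Du}\nu=0$.

Finally, by \eqref{eq:first} and \eqref{eq:div}, the form $X\mapsto\ip{D\nu}{2v\circ X}$ has divergence
\[
\sum_a\ip{DA\xi_a}{\xi_a}+14\ip{D\nu}{v-u}-\ip{D(\nu^2)}{\mathcal B}.
\]
The first term equals $\sum_a\ip{DU_a}{\xi_a}$, because $D$ is skew and $A$ is symmetric. As $v\circ U_a=0$ and $2v\circ\xi_a=\xi_a$, this in turn equals $\ip v{D\gamma}=-\ip{Dv}{\mathcal B}$. The whole divergence is then $-2\ip{Dv}{\mathcal B}-28\ip{Dv}\nu$. So $\int\ip{Dv}{\mathcal B}=0$, and \eqref{eq:Lnu} finishes the proof.
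\end{proof}

\begin{prop}\label{prop:oct}
For every complex $3\times3$ matrix $M$ with real trace,
\begin{align}
Q(\nu M)&=-56\int|vM|^2,\label{eq:o1}\\
Q(u-\tfrac12\nu M)&\leq Q(u)+14|\Sigma|-14\int\|\Theta v-\tfrac12\nu\|^2,\label{eq:o2}\\
Q(v-\tfrac12\nu M)&\leq-Q(u)-14|\Sigma|.\label{eq:o3}
\end{align}
\end{prop}

\begin{proof}
Formula \eqref{eq:o1} follows from \eqref{eq:MM} and Lemma \ref{lem:int}. Together with Lemma \ref{lem:oct}, it gives
\begin{equation}\label{eq:o4}
Q(f-\tfrac12\nu M)\leq Q(f)+\int\Big(\ip f{\Theta L\nu}-14\|\Theta v\|^2\Big),\qquad f\in\{u,v\}.
\end{equation}

For $f=u$, note that $u\circ L\nu=14\nu$ and $2v\circ\nu=\nu$. By Lemma \ref{lem:int},
\[
\int\ip u{\Theta L\nu}=14\int\ip\nu R=28\int\ip\nu{\Theta v}.
\]
Since $\|\Theta v-\frac12\nu\|^2=\|\Theta v\|^2-2\ip\nu{\Theta v}+1$, this proves \eqref{eq:o2}.

For $f=v$, Lemma \ref{lem:int} gives $\int\ip v{\Theta L\nu}=\int\ip{\Theta v}{L\nu}$. Write $\Theta v=cv+Y$ with $Y\in T_vP$. By \eqref{eq:B} and \eqref{eq:Lnu},
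\begin{align*}
\ip{\Theta v}{L\nu}=4\big(c\alpha+\ip Y{\gamma+7\nu}\big)
&\leq4\|\Theta v\|\big(\alpha^2+\tfrac12|\gamma|^2+49\big)^{1/2}\\
&\leq14\|\Theta v\|^2+2\sigma+14 .
\end{align*}
Now \eqref{eq:o3} follows from \eqref{eq:o4} and \eqref{eq:uv}.
\end{proof}

\begin{lem}\label{lem:invertible2}
All eigenvalues of $b=\int q\nu\in\J$ are nonzero.
\end{lem}

\begin{proof}
Move $\Sigma$ by $F_4$ so that $b$ is diagonal, and suppose that $be=0$ for some $e\in\{E_1,E_2,E_3\}$. Lemma \ref{lem:cutoff}(iii) and \eqref{eq:o1} with $M=e$ give $ve\equiv0$, and so $v\circ e\equiv0$.

Let $h=\ip ue$. In an adapted frame at any point, $e=hu+(1-h)z+F_{13}(\epsilon)$ with $|\epsilon|^2=h(1-h)$. Hence $|\nabla h|^2=4h(1-h)$, and \eqref{eq:lapu} gives $\Delta h=16-46h$. This is \eqref{eq:h}.

Differentiate $v\circ e=0$ along $\xi_a$, using $\partial_{\xi_a}v=F_{23}(\beta_a)-\xi_a$. The $F_{23}$ component gives $(1-h)\beta_a=\bar i_a\epsilon$. So wherever $h<1$,
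\[
q\geq36+2\sum_a|\beta_a|^2=22+\frac{14}{1-h}.
\]
The points where $h=1$ are those where $u=e$, and they are isolated. As $q$ is locally bounded on $\Sigma$, there are none.

Put $\phi=(1-h)^{-1/2}$. Then $\phi^2\leq q$ and $\ip{\nabla h}{\nabla\phi}=2h\phi$. Moreover $\Delta\phi=(20-\frac{12}{1-h})\phi$, so that $L\phi\geq(42+\frac2{1-h})\phi\geq44\phi$. Thus \eqref{eq:phi} holds, contradicting Lemma \ref{lem:cone}.
\end{proof}

\begin{proof}[Proof of Theorem A for $\OO P^2$]
Let $\Sigma$ have index one. Move it by $F_4$ so that $b$ is diagonal and $a=\int qv$ has complex entries. The matrix $M=2b^{-1}a$ is complex with real trace, and $\int q(v-\frac12\nu M)=0$. Lemma \ref{lem:cutoff}(iii) and \eqref{eq:o3} give
\[
Q(u)+14|\Sigma|\leq0 .
\]
This inequality is invariant under $F_4$. Now move $\Sigma$ again and repeat the construction with $a=\int qu$. Then \eqref{eq:o2} forces $\Theta v=\frac12\nu$. That is, there are a fixed $R\in\J$ and a fixed derivation $D$ with
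\begin{equation}\label{eq:rigid}
\ip vR=0,\qquad\nu=2v\circ R+Dv\qquad\text{on }\Sigma .
\end{equation}

In particular $u=\nu^2-v$ is a polynomial function of $v$, so $v\colon\Sigma\to P$ is an immersion. By \eqref{eq:first}, $\nu\in T_vP$ is a unit normal for it. The vector $2v\circ R$ is the projection of $R$ to $T_vP$, and it is normal to this immersion because $\ip vR\equiv0$. So the Killing field defined by $D$ is normal along the immersion $v$. Wherever such a field is nonzero, the hypersurface is totally geodesic. But $\OO P^2$ has no totally geodesic hypersurfaces, even locally \cite{Wolf}. Hence $Dv\equiv0$.

Now $\nu=2v\circ R$, and $|\nu|^2=2$ becomes $\ip v{R^2}=1$. Diagonalize $R$ by $F_4$, with eigenvalues $s_1,s_2,s_3$. Then
\[
\sum_jv_{jj}=1,\qquad\sum_js_jv_{jj}=0,\qquad\sum_js_j^2v_{jj}=1 .
\]
The $s_j$ cannot all be equal. If they were distinct, the diagonal of $v$ would be constant. A point of $P$ is determined by any nonzero column, so the points with a given diagonal lie in a smooth image of $S^7\times S^7$. This is impossible, as $v$ immerses a $15$-manifold.

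We may therefore assume that $s_1\neq s_2=s_3$, and then $v_{11}$ is constant. From $\nu_{jl}=(s_j+s_l)v_{jl}$ we see that
\[
u_{11}=4s_1^2v_{11}^2+(s_1+s_2)^2v_{11}(1-v_{11})-v_{11}
\]
is constant too. Since $u_{11}=\cos^2\operatorname{dist}(u,E_1)$, the hypersurface $\Sigma$ lies in a geodesic sphere. By Remark \ref{rmk:tube} it is $C_0$.

Conversely, Theorem \ref{thm:minmax} and Lemma \ref{lem:cutoff}(ii) provide a hypersurface of index one. We have just shown that it is congruent to $C_0$, so $C_0$ has index one.
\end{proof}

\section{Applications}

\subsection{The first width} We begin by comparing the areas of the Clifford hypersurfaces.

\begin{lem}\label{lem:areas}
The minimum of $|C_j|$ over $0\leq j\leq n-1$ is attained only at $j=\lfloor\frac{n-1}2\rfloor$ and $j=\lceil\frac{n-1}2\rceil$, which give congruent hypersurfaces.
\end{lem}

\begin{proof}
Let $f(s)=2\pi^{(s+1)/2}s^{s/2}/\Gamma(\frac{s+1}2)$ for $s>0$. By \eqref{eq:tube}, $|C_j|=f(\ell)f(m-\ell)/(m^{m/2}|S^r|)$, where $\ell=d(j+1)-1$. By convexity of $t^{-2}$,
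\[
(\log f)''(s)=\frac1{2s}-\frac14\sum_{p=0}^\infty\Big(\frac{s+1}2+p\Big)^{-2}>\frac1{2s}-\frac14\int_{s/2}^\infty\frac{dt}{t^2}=0 .
\]
So $f(\ell)f(m-\ell)$ is a strictly increasing function of $|\ell-\frac m2|=d\,|j-\frac{n-1}2|$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $j=\lfloor\frac{n-1}2\rfloor$. Lemma \ref{lem:sweep} gives $\omega_1(P)\leq|C_j|$. The support of the varifold in Theorem \ref{thm:minmax} has index one by Lemma \ref{lem:cutoff}(ii), so it is a Clifford hypersurface by Theorem A. Its mass is therefore at least $|C_j|$, by Lemma \ref{lem:areas}. Thus $\omega_1(P)=|C_j|$.

Suppose that $n=2j+1$. For $(a,\beta)$ in the unit sphere $S^d\subset\R\oplus\K$, consider
\[
T=\begin{pmatrix}aI_{j+1}&\beta I_{j+1}\\ \bar\beta I_{j+1}&-aI_{j+1}\end{pmatrix},\qquad\Omega_T=\{[x]\in\K P^n:x^*Tx>0\}.
\]
The matrix $T$ is Hermitian, with $T^2=I$ and $\tr T=0$. So $\partial\Omega_T$ is congruent to $C_j$, and $\Omega_{-T}$ is the complement of $\Omega_T$ up to a null set. The induced map from $\R P^d$ to the cycle space is continuous, has no concentration of mass, and pulls $\bar\lambda$ back to the generator of $H^1(\R P^d;\mathbb Z_2)$. It is therefore a $d$-sweepout.

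To gain one more parameter, take $(a,\beta,c)$ in the unit sphere $S^{d+1}\subset\R\oplus\K\oplus\R$, define $T$ by the same formula, and use the sets $\{[x]:x^*Tx>c\}$, where $|x|=1$. They vary continuously in $L^1$, and antipodal parameters give complementary sets up to measure zero. Each boundary is either zero or a tube around a copy of $\K P^j$. By \eqref{eq:tube} its area is at most $|C_j|$. The areas tend to zero as the tubes degenerate, so there is no concentration of mass. This is a $(d+1)$-sweepout, and hence $\omega_{d+1}(P)\leq|C_j|=\omega_1(P)$.
\end{proof}

\subsection{Least area and a Willmore-type inequality}

\begin{proof}[Proof of Corollary C]
It suffices to treat a connected hypersurface $\Sigma$. The inequality follows from Lemma \ref{lem:sweep} and Theorem B. If equality holds, $\Sigma$ has index one by Lemma \ref{lem:sweep} and Lemma \ref{lem:cutoff}(ii). Theorem A and Lemma \ref{lem:areas} then identify it.
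\end{proof}

\begin{proof}[Proof of Corollary D]
We follow the method of Ros \cite{Ros}. Let $\partial\Omega_t$, $|t|\leq\frac\pi2$, be the sweepout by level sets of the signed distance to $\Sigma$, as in Lemma \ref{lem:sweep}. Its lift consists of the level sets of the signed distance to $\tS$, and lifting multiplies areas by $|S^r|$. Let $\lambda_1,\ldots,\lambda_m$ be the principal curvatures of $\tS$. They are constant on fibers and sum to $H$, by Section \ref{sub:lift}. The area formula in the sphere gives
\[
|\partial\Omega_t|\leq G(t):=\int_\Sigma\prod_{l=1}^m(\cos t+\lambda_l\sin t)_+ .
\]
Where all factors are positive, the inequality of arithmetic and geometric means gives
\[
\prod_{l=1}^m(\cos t+\lambda_l\sin t)\leq\Big(\cos t+\frac Hm\sin t\Big)^m\leq\Big(1+\frac{H^2}{m^2}\Big)^{m/2}.
\]
Since $\omega_1(P)\leq\max G$, the inequality follows from Theorem B.

In the case of equality, both pointwise inequalities are equalities everywhere on $\Sigma$ at a value $t$ maximizing $G$. If $t\neq0$, then $\tS$ is umbilic, which \eqref{eq:vertical} excludes. So $t=0$, and then $H\equiv0$. Corollary C completes the proof.
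\end{proof}

\begin{thebibliography}{99}

\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018), 379--410.

\bibitem{Baez} J. C. Baez, \emph{The octonions}, Bull. Amer. Math. Soc. \textbf{39} (2002), 145--205.

\bibitem{dCRR} M. do Carmo, M. Ritor\'e and A. Ros, \emph{Compact minimal hypersurfaces with index one in the real projective space}, Comment. Math. Helv. \textbf{75} (2000), 247--254.

\bibitem{CG} J. Chen and P. Gaspar, \emph{Volume spectrum of fiber bundles and the widths of Berger spheres}, arXiv preprint, May 2025.

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 245--342.

\bibitem{Gromov} M. Gromov, \emph{Dimension, non-linear spectra and width}, Geometric aspects of functional analysis (1986/87), Lecture Notes in Math. 1317, Springer, 1988, 132--184.

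\bibitem{Harvey} F. R. Harvey, \emph{Spinors and calibrations}, Academic Press, 1990.

\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018), 963--972.

\bibitem{Li} Y. Li, \emph{An improved Morse index bound of min-max minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018), 933--961.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. \textbf{161} (2012), 2725--2752.

\bibitem{SY} OpenAI, \emph{The Solomon--Yau least-volume theorem}, preprint, September 2026, github.com/openai/math.

\bibitem{Luna} A. Ram\'irez Luna, \emph{Compact minimal hypersurfaces of index one and the width of real projective space}, arXiv preprint, 2019.

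\bibitem{Ros} A. Ros, \emph{The Willmore conjecture in the real projective space}, Math. Res. Lett. \textbf{6} (1999), 487--493.

\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023), 859--895.

\bibitem{Sun} A. Sun, \emph{Widths of two-dimensional tori and their finite quotients}, arXiv:2611.41775.

\bibitem{Viana} C. Viana, \emph{Isoperimetry and volume preserving stability in real projective spaces}, J. Differential Geom. \textbf{125} (2023), 187--205.

\bibitem{Wolf} J. A. Wolf, \emph{Elliptic spaces in Grassmann manifolds}, Illinois J. Math. \textbf{7} (1963), 447--462.

\bibitem{Yokota} I. Yokota, \emph{Exceptional Lie groups}, arXiv:0902.0431.

\bibitem{Zhou} X. Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, J. Differential Geom. \textbf{105} (2017), 291--343.

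\end{thebibliography}

\end{document}
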